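# Subexponential Sparsification Modulo Composites Using Near-Optimal Approximate Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how many linear constraints modulo a fixed integer $m$ can be needed to describe a set of Boolean assignments. For prime $m$, low-degree polynomials show that polynomially many suffice. For composite $m$, the question is governed by the maximum size of a matching vector family in $(\mathbb Z/m\mathbb Z)^n$, for which the best bound known to us is $2^{O(n/\log n)}$. We improve this to $2^{n^{1/2+o(1)}}$. Hence every $n$-variable instance has an equivalent subinstance with that many constraints.

The proof bounds the number of large Fourier coefficients of any distribution that does not concentrate on cosets. The same bound proves the polynomial approximate duality conjecture up to a factor $n^{o(1)}$ in the exponent. It also shows that a Boolean matrix of rank $r$ over a fixed field of odd prime order has communication complexity at most $r^{1/2+o(1)}$. The exponent $1/2$ is optimal in these last two results.

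## 1 Introduction

Sparsifying a constraint satisfaction problem (CSP) means discarding as many constraints as possible while keeping the answer. Jansen and Pieterse [17] showed that this can often be done by linear algebra. If constraints are expressed as equations of low degree, then a basis of these equations implies all the others. Their method also handles inequalities $f(x)\neq 0$ of degree $d$ modulo a prime $p$, where it leaves at most $n^{d(p-1)}+1$ constraints on $n$ variables.

For inequalities modulo a composite number they obtained no upper bound. They connected the difficulty to open problems about polynomials modulo 6, and singled out the constraint "the number of satisfied literals is one or two, modulo six" as a test case.

This test case illustrates our approach. Suppose that none of the $M$ constraints of an instance can be dropped. Then each constraint has an assignment that violates it and satisfies all the others. Record the number of satisfied literals, modulo 6, for every pair of a constraint and one of these assignments. The resulting $M\times M$ matrix consists of inner products in $(\mathbb Z/6\mathbb Z)^{n+1}$. Its off-diagonal entries lie in $\{1,2\}$, and its diagonal entries do not.

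Each assignment therefore sees a far from uniform distribution of values, which yields a large Fourier coefficient of the uniform distribution on the constraints. To bound $M$, we need to know how many large Fourier coefficients a distribution can have. There can be exponentially many if the distribution concentrates on a coset of a subgroup. We show that this is essentially the only way to have many.

**Our results.** We consider the following problem for a fixed integer $m\ge2$.

> **Linear CSP modulo $m$**  **Parameter:** the number of variables $n$
>
> **Input:** A list of constraints $f(x_1,\dots,x_n)\in S$, each given by a polynomial $f$ of degree at most one over $\mathbb Z/m\mathbb Z$ and a set $S\subseteq\mathbb Z/m\mathbb Z$.
>
> **Question:** Does some $0/1$-assignment satisfy all constraints?

It contains both the test case and the 1-Polynomial non-root CSP of [17]. We prove that every instance has a subinstance with the same solutions and at most $2^{n^{1/2+o(1)}}$ constraints. This is an existence statement, and we do not obtain a polynomial-time kernelization.

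The bound holds for all *matching vector families*. These are lists $a_1,\dots,a_M$ and $b_1,\dots,b_M$ in $(\mathbb Z/m\mathbb Z)^n$ with $\langle a_i,b_j\rangle=0$ exactly when $i=j$. Such families underlie the subexponential locally decodable codes of [11, 12], which encode $M$ symbols into $m^n$ symbols. For fixed $m$, our bound shows that these codes have length at least $2^{(\log M)^{2-o(1)}}$. The previous lower bound was $M^{\Omega(\log\log M)}$.

Our main theorem concerns finite abelian groups $G$ with $mG=0$. Call a distribution *$\lambda$-spread* if every coset of every subgroup $V$ has mass at most $|G/V|^{-\lambda}$. Writing $n=\log|G|$, we prove that such a distribution has at most
$$2^{\,n^{o(1)}\log(2/\beta)/\lambda}$$
Fourier coefficients of absolute value at least $\beta$ (Theorem 12).

A further consequence concerns *approximate duality*. If the inner product between two sets of vectors has bias at least $\beta$, how large a pair of subsets has constant inner product? The polynomial approximate duality conjecture (see [4]) predicts density $2^{-O(\sqrt{n\log(2/\beta)})}$. We obtain this bound up to a factor $n^{o(1)}$ in the exponent, for all $\beta$ and every fixed $m$. Table 1 summarizes the results.

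| Quantity | Previous upper bound | This paper | Lower bound |
|---|---|---|---|
| Size of a matching vector family, $m=6$ | $2^{O(n/\log n)}$ | $2^{n^{1/2+o(1)}}$ (Thm. 13) | $n^{\Omega(\log n/\log\log n)}$ |
| Constraints needed for Linear CSP modulo 6 | $2^{O(n/\log n)}$ | $2^{n^{1/2+o(1)}}$ (Cor. 14) | $n^{\Omega(\log n/\log\log n)}$ |
| $\log(1/\text{density})$ in approximate duality, constant bias | $O(n/\log n)$ | $n^{1/2+o(1)}$ (Thm. 15) | $\Omega(\sqrt n)$ |

*Table 1. The previous bounds follow from [5, 8] together with [14, 15]. The lower bounds are explained in Section 5.*

**Related work.** Approximate duality was introduced by Ben-Sasson and Ron-Zewi [6]. Ben-Sasson, Lovett and Ron-Zewi [5] derived the exponent $n/\log n$ from the polynomial Freiman–Ruzsa conjecture. Bhowmick, Dvir and Lovett [8] extended this to matching vector families. That conjecture was later proved by Gowers, Green, Manners and Tao [14, 15]. The number of constraints that cannot be dropped is known as non-redundancy [7], and its connections to matching vectors and locally decodable codes are developed in [9, 10].

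We use the entropic theorem of [15] as a black box. We also borrow from its proof the device of comparing rows, columns and diagonals of an $m\times m$ array. Our martingale is a version of Arıkan's polarization [3], which was combined with the Freiman–Ruzsa theorem for another purpose in [1]. Passing to a spread restriction is familiar from [2]. We also recall a recent theorem of A. Cohen on sets of moderate doubling in $\mathbb F_2^n$ that is close in spirit to Lemma 7, although we do not use it.

## 2 Preliminaries

Logarithms have base 2, and random variables take finitely many values. A finite abelian group $G$ is *$m$-torsion* if $mG=0$. Its character group is $\widehat G$. For a distribution $\mu$ on $G$, put $\widehat\mu(\chi)=\sum_x\mu(x)\chi(x)$ and
$$\operatorname{Spec}_\beta(\mu)=\{\chi\in\widehat G:|\widehat\mu(\chi)|\ge\beta\}.$$
The spreadness parameter always satisfies $0<\lambda\le1$.

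For a subgroup $V$, let $\pi\colon G\to G/V$ be the quotient map and let $U_V$ be uniform on $V$. We allow $V$ to depend on variables that are being conditioned on. In that case, each value of these variables contributes to a conditional entropy using its own $\pi$.

The *Ruzsa distance* is $d[A;B]=H(A'-B')-\frac12H(A)-\frac12H(B)$, where $A'$ and $B'$ are independent copies of $A$ and $B$. We need two published results.

**Theorem 1** ([15, Theorem 1.3])**.** *If $A$ and $B$ take values in an $m$-torsion group $G$, then some subgroup $V$ satisfies $d[A;U_V]\le O(m^3)\,d[A;B]$.*

**Lemma 2** (Entropic Balog–Szemerédi–Gowers lemma; see [14, 15])**.** *Let $A,B$ be jointly distributed in a finite abelian group, and let $S=A+B$. Then*
$$\mathbb E_{s\sim S}\,d[(A\mid S=s);(B\mid S=s)]\le 3I(A;B)+2H(S)-H(A)-H(B).$$

Since $2d[A;U_V]=H(\pi A)+\bigl(\log|V|-H(A\mid\pi A)\bigr)$ is a sum of two nonnegative terms, we have
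$$H(\pi A)\le2d[A;U_V],\qquad \bigl|H(A)-\log|V|\bigr|\le2d[A;U_V].\tag{1}$$

A sequence of random variables is *exchangeable* if its law is invariant under permutations. Its *total correlation* is the sum of the individual entropies minus the joint entropy. Replacing disjoint subfamilies by functions of them does not increase the total correlation. If the total correlation is at most $e$, we have two facts.

* **(F1)** Functions of disjoint subfamilies have mutual information at most $e$. So conditioning additionally on variables from a disjoint subfamily lowers a conditional entropy by at most $e$.
* **(F2)** If $A,B,C$ are $G$-valued functions of disjoint subfamilies, then
$$H(A+B+C)-H(B+C)\le H(A+B)-H(B)+e.$$

To see (F2), use submodularity to get $H(A,B,C)+H(A+B+C)\le H(A,B+C)+H(A+B,C)$. Then apply subadditivity on the right, and $H(A,B,C)\ge H(A)+H(B)+H(C)-e$ on the left.

**Lemma 3.** *For every distribution $\mu$ on $G$ and every $\lambda$, there is a coset $x+G'$ of mass at least $|G|^{-\lambda}$ with the following property. After conditioning on this coset and translating by $-x$, the distribution is $\lambda$-spread on $G'$.*

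*Proof.* Choose a coset that maximizes $\mu(x+G')\,|G'|^{-\lambda}$. Comparison with $G$ gives the bound on its mass. Comparison with the cosets contained in it gives spreadness. ∎

## 3 Upper bounds on the large spectrum

If $\mu$ has many large Fourier coefficients, then a sum of $J$ independent samples lands in a very small set with probability $2^{-O(J)}$. Conditioning on this event leaves the samples exchangeable and only weakly dependent. We show that for spread $\mu$ and suitable $J$, any such sum has almost full entropy, which is incompatible with lying in a very small set.

### 3.1 Finding a subgroup

Fix an integer $T\ge1$ and put $N=2m^{T+2}$. Let $G$ be $m$-torsion and let $n=\log|G|$. Let $Z_1,\dots,Z_{2N}$ be exchangeable $G$-valued variables with total correlation at most $e$.

In this subsection, $c$ denotes constants depending only on $m$. Constants hidden in $O(\cdot)$ may also depend on $T$.

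**Definition 4.** A *source* $\mathcal S=(Y\mid W)$ consists of an integer linear form $Y$ in the $Z_i$ and a tuple $W$ of such forms. A *copy* is obtained by renaming variables. Different copies always use disjoint sets of variables.

Put $h(\mathcal S)=H(Y\mid W)$. For an integer matrix $A$ with $r$ columns, take $r$ copies and put
$$h_A(\mathcal S)=H\bigl(A(Y_1,\dots,Y_r)^{\mathsf T}\mid W_1,\dots,W_r\bigr).$$
Write $\sigma(\mathcal S)$ for $h_A(\mathcal S)$ when $A$ is a row of $m$ ones. For an $m\times m$ array of copies $(Y_{ij}\mid W_{ij})$, put
$$\iota(\mathcal S)=I\bigl(\text{row sums};\ \text{column sums}\ \big|\ \text{total sum},\ (W_{ij})_{i,j}\bigr).$$

Finally, take copies $(Y_j\mid W_j)$ for $0\le j<m$. Let $S_0=\sum_jY_j$, and let $S_k=Y_k$ for $1\le k<m$. The $m$ *children* of $\mathcal S$ are
$$\mathcal S^k=(S_k\mid S_0,\dots,S_{k-1},W_0,\dots,W_{m-1}),\qquad 0\le k<m.$$

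We will start from a source on at most $2m$ variables and pass to children at most $T$ times. The $2N$ variables suffice for all copies that we use.

**Lemma 5.** *For uniformly random $k\in\{0,\dots,m-1\}$, the following hold.*

1. $h(\mathcal S)-e\le\mathbb E\,h(\mathcal S^k)\le h(\mathcal S)$.
2. $\mathbb E\,h_A(\mathcal S^k)\le h_A(\mathcal S)$ *for every $A$.*
3. $\mathbb E\,\sigma(\mathcal S^k)\le\sigma(\mathcal S)-\iota(\mathcal S)/m$.

*Proof.* By the chain rule, $\sum_kh(\mathcal S^k)=H(Y_0,\dots,Y_{m-1}\mid W_0,\dots,W_{m-1})$. Part 1 follows from subadditivity and (F1).

For the other parts, take an $r\times m$ array of copies of $\mathcal S$, and let $W$ be the tuple of all their conditions. Form $S_{i,k}$ from row $i$ as in Definition 4. Put $Q_k=A(S_{1,k},\dots,S_{r,k})^{\mathsf T}$, and let $R=(S_{i,0})_i$ be the tuple of row sums.

Then $h_A(\mathcal S^0)=H(Q_0\mid W)$. For $k\ge1$ we have $h_A(\mathcal S^k)\le H(Q_k\mid Q_0,\dots,Q_{k-1},R,W)$. Summing gives
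$$\sum_kh_A(\mathcal S^k)\le H(Q_0,\dots,Q_{m-1}\mid W)-I(Q_1,\dots,Q_{m-1};R\mid Q_0,W).$$
The tuple $(Q_k)_k$ carries the same information as the images under $A$ of the $m$ columns. So the first term is at most $m\,h_A(\mathcal S)$. When $A$ is a row of $m$ ones, the subtracted term is $\iota(\mathcal S)$. ∎

Given $\mathcal S$, choose $t$ uniformly from $\{0,\dots,T-1\}$. Obtain a source $\mathcal D$ by passing to a uniformly random child $t$ times. Take an array of copies $(Y_{ij}\mid W_{ij})$ of $\mathcal D$, indexed by $i,j\in\{0,\dots,m-1\}$ and using only $Z_1,\dots,Z_N$. Define
$$P=\sum_{i,j}i\,Y_{ij},\qquad w=\Bigl(\sum_{i,j}Y_{ij},\ \sum_{i,j}(i+j)Y_{ij},\ (W_{ij})_{i,j}\Bigr).$$
Entropies below are computed for fixed $\mathcal D$. The symbol $\mathbb E$ averages over $\mathcal D$, and also over $w$ where needed.

**Lemma 6.** *There is a subgroup $V$, determined by $\mathcal D$ and $w$, for which the following hold with*
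$$\rho=\frac cT\min\{h(\mathcal S),\,n-h(\mathcal S)\}+O(e).$$

1. $\bigl|\mathbb E\log|V|-\mathbb E\,H(P\mid w)\bigr|\le\rho$.
2. *Suppose that $X$ is $G$-valued and that $(X,W')$ has mutual information at most $e$ with the array. Then*
$$\mathbb E\,H(\pi X\mid w,W')\le\mathbb E\bigl[H(P+X\mid w,W')-H(P\mid w)\bigr]+\rho.$$

*Proof.* By (F1), every source satisfies $\sigma\ge h-e$. By Lemma 5(1), a random descendant at depth $T$ therefore has expected $\sigma$ at least $h(\mathcal S)-(T+1)e$. On the other hand, $\sigma(\mathcal S)\le\min\{m\,h(\mathcal S),n\}$. Telescoping Lemma 5(3) gives
$$\mathbb E\,\iota(\mathcal D)\le\frac{m^2}T\min\{h(\mathcal S),\,n-h(\mathcal S)\}+O(e).\tag{2}$$

Let $P'=\sum_{i,j}j\,Y_{ij}$. The variables $P$ and $P'$ are functions of the row sums and the column sums, respectively. Because $mG=0$, the variable $P+P'$ is a function of the sums along the diagonals $i+j\equiv\text{const}\pmod m$.

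A permutation of the array turns any two of these three directions into rows and columns. So, conditionally on the total sum and all $W_{ij}$, each pair among $P,P',P+P'$ has mutual information at most $\iota(\mathcal D)$.

Any two of these three variables determine the third. Expanding the definitions shows that the right side of Lemma 2, for $A=P$ and $B=P'$, equals the sum of the three pairwise mutual informations. Hence
$$\mathbb E_w\,d[(P\mid w);(P'\mid w)]\le3\iota(\mathcal D).$$
Apply Theorem 1 for each value of $w$ to obtain $V$. Then (1) and (2) give part 1. They also give $\mathbb E\,H(\pi P\mid w)\le\rho/3$, once the constants in $\rho$ are large enough.

For part 2, split $H(P+X\mid w,W')$ into two terms:
$$H(\pi(P+X)\mid w,W')\ \ge\ H(\pi X\mid w,W')-H(\pi P\mid w),$$
$$H(P+X\mid\pi(P+X),w,W')\ \ge\ H(P\mid\pi P,X,w,W')\ \ge\ H(P\mid w)-H(\pi P\mid w)-e.$$
Adding these inequalities and averaging proves the statement. ∎

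We apply Lemma 6 in two ways. The first is useful when the entropy is small, and the second when it is close to $n$. Write $\varphi(r)=H(Z_1+\dots+Z_r)$, and let $\omega$ denote the random choices that determine $\mathcal D$.

**Lemma 7.** *Let $\psi=H(Z_1\mid Z_1+Z_2,\,Z_1+Z_3)$. There is a subgroup $V$, determined by $Z_1,\dots,Z_N$ and $\omega$, such that $\mathbb E\log|V|\le c\,\varphi(1)+O(e)$ and*
$$\sum_{s=0}^{T-1}\Bigl[\varphi(m^s)-H\bigl(\pi(Z_{N+1}+\dots+Z_{N+m^s})\mid Z_1,\dots,Z_N,\omega\bigr)\Bigr]\ \ge\ \psi-\frac cT\varphi(1)-O(e).$$

*Proof.* Apply Lemma 6 to the source $\mathcal S$ with $Y=Z_1$ and empty $W$. We have $\mathbb E\,H(P\mid w)\le m^2\,\mathbb E\,h(\mathcal D)\le m^2\varphi(1)$. The bound on $|V|$ follows from Lemma 6(1).

For any source, take three copies and define
$$\psi(\mathcal D)=H(Y_1\mid Y_1+Y_2,\,Y_1+Y_3,\,W_1,W_2,W_3).$$
By (F1), this is $3h(\mathcal D)-h_A(\mathcal D)$ up to $O(e)$, where $A$ has rows $(1,1,0)$ and $(1,0,1)$. So Lemma 5 gives $\mathbb E\,\psi(\mathcal D)\ge\psi-O(e)$.

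Let $(Y^*\mid W^*)$ be a copy of $\mathcal D$ on variables with index greater than $N$. Once all array entries except $Y_{10}$ and $Y_{01}$ are fixed, $P$ reduces to $Y_{10}$, and both sums in $w$ reduce to $Y_{10}+Y_{01}$. By (F1), therefore,
$$H(Y^*\mid P+Y^*,w,W^*)\ge\psi(\mathcal D)-e.$$
The chain rule and subadditivity now give
$$H(P+Y^*\mid w,W^*)\le H(P\mid w)+H(Y^*\mid w,W^*)-\psi(\mathcal D)+e.$$
Inserting this into Lemma 6(2), we get
$$\mathbb E\,H(Y^*\mid\pi Y^*,w,W^*)\ge\psi-\frac cT\varphi(1)-O(e).\tag{3}$$

Fix $\omega$. By the definition of children, $Y^*$ is a sum of $m^s$ distinct variables for some $s<T$. The term with this $s$ in the statement is at least
$$H(Y^*\mid w)-H(\pi Y^*\mid w)\ \ge\ H(Y^*\mid\pi Y^*,w,W^*).$$
All other terms are nonnegative. Averaging over $\omega$ and using (3) finishes the proof. ∎

**Lemma 8.** *Let $X$ be a further $G$-valued variable. Suppose that the $Z_i$ are exchangeable conditionally on $X$, and that $Z_1,\dots,Z_{2N},X$ have total correlation at most $e$. Put*
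$$K_0=m^2(m-1),\qquad\delta=n-\varphi(1),\qquad g=\max\{0,\,H(Z_1+X)-H(Z_1)\}.$$
*There is a subgroup $V$, determined by $Z_1,\dots,Z_N$ and $\omega$, such that*
$$\mathbb E\log|G/V|\ge n-\varphi(K_0)-\frac cT\delta-O(e),$$
$$H(\pi X\mid Z_1,\dots,Z_N,\omega)\le Ng+\frac cT\delta+O(e).$$

*Proof.* Apply Lemma 6 to the source $\mathcal S=(Y\mid W)$ given by
$$Y=Z_1-Z_{m+1},\qquad W=(Z_1-Z_i,\ Z_{m+1}-Z_{m+i})_{2\le i\le m}.$$
The tuple $(W,Z_{m+1})$ has $2m-1$ entries, and together with $Y$ it determines $Z_1,\dots,Z_{2m}$. Hence
$$h(\mathcal S)\ge H(Y\mid W,Z_{m+1})\ge 2m\varphi(1)-e-(2m-1)n=n-2m\delta-e.$$
It follows that $\rho\le c\delta/T+O(e)$.

Let $A$ be the row of coefficients of $P$. For $1\le i<m$ we have $iY=iZ_1+(m-i)Z_{m+1}$. This differs from a sum of $m$ distinct variables by a function of $W$. As $A$ has $m(m-1)$ nonzero entries, $h_A(\mathcal S)\le\varphi(K_0)$. Lemma 5(2) now gives
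$$\mathbb E\,H(P\mid w)\le\mathbb E\,h_A(\mathcal D)\le\varphi(K_0),$$
and the first assertion follows from Lemma 6(1).

For the second assertion, define a *positive shift* of a source $(Y\mid W)$. It is a set of the source's variables such that adding any common $x\in G$ to all of them fixes $W$ and adds $x$ to $Y$. A *negative shift* subtracts $x$ from $Y$ instead.

The source $\mathcal S$ has shifts of both signs, namely $\{Z_1,\dots,Z_m\}$ and $\{Z_{m+1},\dots,Z_{2m}\}$. Children inherit this property. For child $0$, shift a single copy. For child $k\ge1$, shift copies $k$ and $0$ with opposite signs. Finally, $(P\mid w)$ has a positive shift: shift copy $(1,0)$ positively and copy $(0,1)$ negatively.

Let $Z_i'=Z_i+X$ for the variables in this last shift, and let $Z_i'=Z_i$ otherwise. Then $(P+X,w)$ is a function of $Z_1',\dots,Z_N'$. Therefore
$$H(P+X\mid w)-H(P\mid w)\le I(X;P+X,w)\le I(X;Z_1',\dots,Z_N').$$
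The right side is at most $\sum_{i\le N}H(Z_i')-H(Z_1,\dots,Z_N\mid X)\le Ng+e$. Apply Lemma 6(2) with empty $W'$, and then condition on all of $Z_1,\dots,Z_N$. ∎

### 3.2 Sums of a spread distribution

From now on, constants depend only on $m$ and $\varepsilon$. Relative entropy is denoted by $D(\cdot\,\|\,\cdot)$.

**Theorem 9.** *For every $m\ge2$ and $\varepsilon>0$ there is a constant $C$ with the following property. Let $\mu$ be $\lambda$-spread on an $m$-torsion group $G$ with $n=\log|G|\ge1$. Then there is a positive integer $J\le Cn^\varepsilon\lambda^{-1-\varepsilon}$ such that, for every $\kappa\ge1$ and every exchangeable sequence $x_1,\dots,x_J$ whose law has relative entropy at most $\kappa J$ from $\mu^{\otimes J}$,*
$$H(x_1+\dots+x_J)\ge n-C\kappa J.$$

*Proof.* The integer $J$ will be fixed at the end, depending only on $m,\varepsilon,n,\lambda$. Let $\kappa_i$ be the average relative entropy from $\mu$ of $x_i$, given $x_1,\dots,x_{i-1}$. By exchangeability, the $\kappa_i$ are nondecreasing. Their sum is at most $\kappa J$, so $\kappa_i\le2\kappa$ for $i\le J/2$.

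Consequently, if $u+r\le J/2$, the samples $x_{u+1},\dots,x_{u+r}$ have average total correlation at most $2\kappa r$, conditionally on $x_1,\dots,x_u$.

An *environment* $\mathcal E$ consists of an integer $u$, auxiliary randomness $\omega$ independent of the samples, and a subgroup $V$ determined by $x_1,\dots,x_u,\omega$. Its *size* is $s(\mathcal E)=\mathbb E\log|G/V|$. For a variable $Y$ formed from later samples, put
$$H_{\mathcal E}(Y)=H(\pi Y\mid x_1,\dots,x_u,\omega).$$
A *block of length $j$* is a sum of $j$ distinct samples that have not been conditioned on. We denote it by $\Sigma_j$. Disjoint blocks of equal length are exchangeable.

The first claim shows that entropy grows almost linearly with the length of a block, in all quotients at once, until it reaches a constant fraction of the maximum.

**Claim 10.** *There are constants $\lambda_*\in(0,1]$, $A_0$ and $B_0$, and an integer $j_0=O(\lambda^{-1-\varepsilon})$, such that every environment with $u+B_0j_0\le J/2$ satisfies*
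$$H_{\mathcal E}(\Sigma_{j_0})\ge\lambda_*\,s(\mathcal E)-A_0\kappa j_0.$$

*Proof.* Choose an integer $K>6$ with $(K/6)^{1+\varepsilon}\ge K$. Let $c\ge1$ be the constant of Lemma 7. Put
$$T=\lceil2cK\rceil,\quad N=2m^{T+2},\quad M=2Km^T,\quad L=cM,$$
and set $\lambda_*=3/(KL)$ and $B_0=2(M+2)N$.

Let $\lambda_t=\lambda(K/6)^t$, and let $t_*$ be the first $t\ge0$ with $\lambda_t>\lambda_*$. For $t\le t_*$ we prove by induction that
$$H_{\mathcal E}(\Sigma_{K^t})\ge\lambda_t\,s(\mathcal E)-A_0\kappa K^t\qquad\text{whenever }u+B_0K^t\le J/2.\tag{4}$$
This suffices, because $j_0=K^{t_*}\le K\lambda^{-1-\varepsilon}$.

For $t=0$, note that every distribution $\nu$ on $G$ satisfies
$$H(\pi\nu)+D(\nu\|\mu)\ge H(\pi\nu)+D(\pi\nu\|\pi\mu)\ge\lambda\log|G/V|,$$
where the last step uses spreadness. Apply this to the conditional law of $x_{u+1}$ and average. This gives (4) provided $A_0\ge2$.

For the inductive step, suppose that $\lambda_t\le\lambda_*$. Fix $\mathcal E$ with $u+B_0K^{t+1}\le J/2$. Put $e=\kappa K^{t+1}$ and $h=H_{\mathcal E}(\Sigma_{K^{t+1}})$.

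For each value of the conditioned variables, apply Lemma 7 inside $G/V$ to the images of fresh blocks of length $K^{t+1}$. Condition on the first $N$ of these blocks, and replace $V$ by the preimage of the subgroup found. This produces a new environment. The inequalities of Lemma 7 are linear, so they can be averaged, and the average total correlation is $O(e)$.

Repeating the operation gives environments $\mathcal E=\mathcal E_0,\mathcal E_1,\dots,\mathcal E_M$. Block entropies do not increase along this sequence, and
$$s(\mathcal E_i)\ge s(\mathcal E)-Lh-O(e)\qquad(0\le i\le M).\tag{5}$$

The potential $\Phi_i=\sum_{r=0}^{T-1}H_{\mathcal E_i}(\Sigma_{m^rK^{t+1}})$ is nonnegative and is initially at most $m^Th$. So some $i<M$ has $\Phi_i-\Phi_{i+1}\le h/(2K)$.

Work in this environment $\mathcal E_i$, suppressing its quotient and its conditioning from the notation. Let $R,R',R''$ be disjoint blocks of length $K^{t+1}$. Lemma 7 and the choice of $T$ give
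$$H(R\mid R+R',R+R'')\le h/K+O(e).\tag{6}$$

Write $R=Y_1+\dots+Y_K$ with blocks $Y_l$ of length $K^t$, and put $\Delta=H(Y_1+R')-H(R')$. By (F2), $\Delta$ exceeds each of the $K$ increments of the sequence $H(Y_1+\dots+Y_l)$, $0\le l\le K$, by at most $O(e)$. Hence $\Delta\le h/K+O(e)$.

Conditioning on $Y_2,\dots,Y_K$ and using (F1) shows that the left side of (6) is at least
$$H(Y_1\mid Y_1+R',Y_1+R'')-O(e)\ \ge\ H(Y_1)-2\Delta-O(e).$$
We conclude that $H_{\mathcal E_i}(\Sigma_{K^t})\le3h/K+O(e)$.

The choice of $B_0$ leaves enough samples to apply (4) to $\mathcal E_i$. Together with (5), this gives
$$3h/K+O(e)\ge\lambda_t\bigl(s(\mathcal E)-Lh\bigr)-A_0\kappa K^t.$$
Since $\lambda_tL\le3/K$, it follows that
$$h\ge\lambda_{t+1}\,s(\mathcal E)-A_0e/6-O(e).$$
The hidden constant does not depend on $A_0$ or $t$. So a sufficiently large $A_0$ closes the induction. ◁

The second claim shows that beyond length $j_0$, the missing entropy decays at any prescribed polynomial rate, up to the error caused by dependence. Put $\delta(j)=n-H(x_1+\dots+x_j)$ and $\eta=(2K_0)^{-1/\varepsilon}$.

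**Claim 11.** *There are positive integer constants $R_0$ and $C_1$ such that every multiple $j$ of $j_0$ with $j\ge R_0j_0$ and $C_1j\le J/2$ satisfies*
$$\delta(2K_0j)\le\eta\,\delta(j)+C_1\kappa j.$$

*Proof.* Apply Lemma 8 with a new constant $T$, chosen below. Take the $Z_i$ to be consecutive blocks of length $2j$, and $X$ to be a later block of length $j_0$. For large enough $C_1$, all samples needed lie in the first half of the sequence. The total correlation is then $O(\kappa j)$.

Let $r=j/j_0$. By (F2), the difference $H(\Sigma_{2j+j_0})-H(\Sigma_{2j})$ exceeds each of the increments
$$H(\Sigma_{(i+1)j_0})-H(\Sigma_{ij_0}),\qquad r\le i<2r,$$
by at most $O(\kappa j)$. These increments sum to at most $\delta(j)$. So the quantity $g$ of Lemma 8 is at most $\delta(j)/r+O(\kappa j)$. By (F1), we also have $\delta(2j)\le\delta(j)+O(\kappa j)$.

The subgroup given by Lemma 8 defines an environment, to which Claim 10 applies. Combining that claim with both inequalities of Lemma 8 gives
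$$\lambda_*\,\delta(2K_0j)\le\Bigl(\frac Nr+\frac{2c}T\Bigr)\delta(j)+O(\kappa j).$$
First choose $T\ge4c/(\eta\lambda_*)$, which fixes $N$. Then choose $R_0\ge2N/(\eta\lambda_*)$, and finally choose $C_1$ large enough. ◁

Let $q\ge0$ be the least integer with $\eta^qn\le1$, so that $(2K_0)^q\le2K_0n^\varepsilon$. Set $j=(2K_0)^qR_0j_0$ and $J=2C_1j$. Then $J=O(n^\varepsilon\lambda^{-1-\varepsilon})$.

Applying Claim 11 $q$ times and summing the geometric series of errors gives $\delta(j)\le1+C_1\kappa j$. The whole sequence has total correlation at most $\kappa J$. By (F1),
$$H(x_1+\dots+x_J)\ge H(x_1+\dots+x_j\mid x_{j+1},\dots,x_J)\ge n-\delta(j)-\kappa J.$$
Since $\kappa\ge1$, the theorem follows. ∎

### 3.3 The number of large Fourier coefficients

**Theorem 12.** *For every $m\ge2$ and $\varepsilon>0$ there is a constant $C$ with the following property. If $\mu$ is $\lambda$-spread on an $m$-torsion group $G$ with $|G|\le2^n$, and $0<\beta\le1$, then*
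$$\log|\operatorname{Spec}_\beta(\mu)|\le\frac{C\,n^\varepsilon\log(2/\beta)}\lambda.$$

*Proof.* We may assume that $n=\log|G|\ge1$. If $\lambda<1/n$, the trivial bound $n$ suffices. Otherwise, Theorem 9 applied with $\varepsilon/2$ provides $J=O(n^\varepsilon/\lambda)$.

Write $S=\operatorname{Spec}_\beta(\mu)$. For each $\chi\in S$, choose $\zeta_\chi$ of modulus one with $\zeta_\chi\,\widehat\mu(\chi)^J=|\widehat\mu(\chi)|^J$. Define
$$F(x)=\frac1{|S|}\sum_{\chi\in S}\zeta_\chi\,\chi(x),\qquad \Omega=\{x\in G:|F(x)|\ge\beta^J/2\}.$$
By orthogonality of characters, the average of $|F|^2$ over $G$ is $1/|S|$. Thus
$$\log|\Omega|\le n+2+2J\log(1/\beta)-\log|S|.\tag{7}$$

For independent samples from $\mu$, we have $\mathbb E\,F(x_1+\dots+x_J)\ge\beta^J$. Since $|F|\le1$, the sum lies in $\Omega$ with probability at least $\beta^J/2$. Condition on this event. The resulting law is exchangeable, and its relative entropy from $\mu^{\otimes J}$ is at most $J\log(2/\beta)$.

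Theorem 9 with $\kappa=\log(2/\beta)$ now gives $\log|\Omega|\ge n-O(J\log(2/\beta))$. Comparing this with (7) proves the theorem. ∎

## 4 Sparsification upper bounds

### 4.1 Linear constraints modulo an integer

Call a list of pairs $(a_i,\chi_i)\in G\times\widehat G$ a *matching family* if $\chi_i(a_j)\ne\chi_i(a_i)$ whenever $j\ne i$. A matching vector family is a special case, with $\chi_i(a)=\exp(2\pi\mathrm i\langle a,b_i\rangle/m)$.

**Theorem 13.** *For fixed $m$ and $\varepsilon>0$, every matching family in an $m$-torsion group of order at most $2^n$, $n\ge1$, has size $2^{O(n^{1/2+\varepsilon})}$. In particular, the same bound holds for matching vector families in $(\mathbb Z/m\mathbb Z)^n$.*

*Proof.* We use induction on $m$. For $m=1$, the family has at most one member.

Let $m\ge2$, and consider a family of size $M$. Its elements $a_i$ are distinct. Apply Lemma 3 to their uniform distribution, with $\lambda=n^{-1/2}$. Keep the members in the resulting coset, translate them, and restrict the characters. This gives a matching family in a subgroup $G'$, of size $M'\ge M2^{-\sqrt n}$. The uniform distribution $\mu$ on its elements is $\lambda$-spread on $G'$. If $M'<2m$, we are done.

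Otherwise, $\chi_i$ takes the value $\chi_i(a_i)$ with probability $1/M'\le1/(2m)$. Expanding the indicator of this event gives
$$\frac m{M'}=1+\sum_{k=1}^{m-1}\chi_i(a_i)^{-k}\,\widehat\mu(\chi_i^k).$$
So for every $i$, there is a $k$ with $1\le k<m$ and $\chi_i^k\in\operatorname{Spec}_{1/(2m)}(\mu)$.

By Theorem 12, this spectrum has size $2^{O(n^{1/2+\varepsilon})}$. We can therefore keep a fraction $2^{-O(n^{1/2+\varepsilon})}$ of the members, on which both $k$ and $\chi_i^k$ are constant. Fix one of their characters, and call it $\chi$. Keep a further fraction of at least $1/m$, on which $\chi(a_i)$ is constant.

The characters $\chi_i/\chi$ are trivial on $kG'$. The pairs $(a_i+kG',\ \chi_i/\chi)$ thus form a matching family in $G'/kG'$. This group is $\gcd(k,m)$-torsion, and $\gcd(k,m)<m$, so the induction hypothesis applies. ∎

**Corollary 14.** *For fixed $m$ and $\varepsilon>0$, every $n$-variable instance of Linear CSP modulo $m$ has a subinstance with the same solutions and $2^{O(n^{1/2+\varepsilon})}$ constraints.*

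*Proof.* Take an inclusion-minimal subinstance with the same solutions. For each of its constraints $f_i\in S_i$, some assignment $x^{(i)}$ violates that constraint and no other. At least a fraction $2^{-m}$ of the constraints share the same set $S$. Keep only these.

Regard each $f_i$ as an element $a_i$ of $(\mathbb Z/m\mathbb Z)^{n+1}$, and define $\chi_i(f)=\exp(2\pi\mathrm i f(x^{(i)})/m)$. We have $f_i(x^{(i)})\notin S$, whereas $f_j(x^{(i)})\in S$ for $j\ne i$. So these pairs form a matching family, and Theorem 13 applies. ∎

### 4.2 Approximate duality

**Theorem 15.** *Fix $m\ge2$ and $\varepsilon>0$. Let $G$ be $m$-torsion with $|G|\le2^n$, $n\ge1$. Let $\mu$ and $\nu$ be distributions on $G$ and $\widehat G$ such that $|\mathbb E_{a\sim\mu,\chi\sim\nu}\,\chi(a)|\ge\beta>0$. Then there are sets $A\subseteq G$ and $B\subseteq\widehat G$ such that $\chi(a)$ is constant on $A\times B$ and*
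$$\mu(A),\ \nu(B)\ \ge\ 2^{-O\left(n^\varepsilon\sqrt{n\log(2/\beta)}\right)}.$$

*Proof.* Let $\kappa=\log(2/\beta)$. If $\kappa>n$, take a heaviest point of each distribution. Otherwise, put $\lambda=\sqrt{\kappa/n}$.

Choose $\zeta$ of modulus one with $\operatorname{Re}(\zeta\,\mathbb E\,\chi(a))\ge\beta$. The set $A_1$ of all $a$ with $\operatorname{Re}(\zeta\,\mathbb E_\chi\,\chi(a))\ge\beta/2$ has mass at least $\beta/2$. Apply Lemma 3 to $\mu$ conditioned on $A_1$. This gives a set $A_2=A_1\cap(x+G')$ of mass at least $(\beta/2)2^{-\lambda n}$, whose translated conditional distribution $\mu'$ is $\lambda$-spread on $G'$.

Since $A_2\subseteq A_1$, the bias between $A_2$ and $\nu$ is at least $\beta/2$. Hence a set of characters of $\nu$-mass at least $\beta/4$ restricts on $G'$ to members of $\operatorname{Spec}_{\beta/4}(\mu')$. By Theorem 12, this spectrum has size $2^{O(n^\varepsilon\sqrt{n\kappa})}$.

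Classify these characters by their restriction to $G'$ and their value at $x$, and let $B$ be a heaviest class. All members of $B$ agree on $x+G'$. Let $A$ be a heaviest subset of $A_2$ on which their common value is constant, so that $\mu(A)\ge\mu(A_2)/m$. Since $\kappa\le\sqrt{n\kappa}=\lambda n$, both sets have the required mass. ∎

Lovett [18] proved that Boolean matrices of real rank $r$ have communication complexity $O(\sqrt r\log r)$. We obtain the same exponent when only the rank modulo an odd prime is small.

**Corollary 16.** *Fix an odd prime $p$ and $\varepsilon>0$. A $0/1$-matrix of rank $r\ge1$ over $\mathbb F_p$ has deterministic communication complexity $O(r^{1/2+\varepsilon})$.*

*Proof.* Write the entries as inner products in $\mathbb F_p^r$. Every convex combination of $1$ and $\exp(2\pi\mathrm i/p)$ has modulus at least $1/2$. By Theorem 15, every submatrix therefore contains a constant rectangle of relative size at least $\gamma=2^{-O(r^{1/2+\varepsilon/2})}$.

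We now follow Nisan and Wigderson [19]. Delete repeated rows and columns, which leaves at most $p^{2r}$ entries. Suppose the current matrix has rank $r'\ge2$, and take a large constant rectangle. The submatrix formed by its rows and the submatrix formed by its columns have ranks summing to at most $r'+1$. So one of them has rank at most $3r'/4$.

The corresponding player announces whether their input lies in that submatrix. A positive answer reduces the rank by a constant factor. A negative answer removes at least a fraction $\gamma$ of the entries. Matrices of rank at most one need only constant communication.

Every path thus has $O(\log r)$ positive answers and $O(r/\gamma)$ negative answers. The protocol has $(r/\gamma)^{O(\log r)}$ leaves. Balancing the protocol tree gives cost $O(\log r\cdot\log(r/\gamma))$. ∎

## 5 Lower bounds

For comparison, we record two known constructions.

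**Proposition 17.** *The exponent $1/2$ of $n$ in Theorem 15, and of $r$ in Corollary 16, cannot be lowered, already over $\mathbb F_3$.*

*Proof.* Consider the $0/1$-matrix with entries $\langle x,y\rangle^2=\langle x\otimes x,\,y\otimes y\rangle$, for $x,y\in\mathbb F_3^t$. It has rank at most $t^2$ and bias at least $1/2$.

On a constant rectangle, $\langle x,y\rangle$ misses a value of $\mathbb F_3$. Some nontrivial character of $\langle x,y\rangle$ then has mean of modulus at least $1/2$ on that rectangle. By Parseval's identity and Cauchy–Schwarz, this modulus is at most $(3^t\gamma)^{-1/2}$ for a rectangle of density $\gamma$. Hence $\gamma\le4\cdot3^{-t}$, which also forces communication $\Omega(t)$. ∎

**Proposition 18.** *If $m$ has at least two distinct prime divisors, then the bound in Corollary 14 cannot be made smaller than $n^{\Omega(\log n/\log\log n)}$.*

*Proof.* Grolmusz [16] constructed this many subsets of $\{1,\dots,n\}$ whose sizes are divisible by $m$, while their pairwise intersections have sizes not divisible by $m$. For each such set $F$, impose the constraint $\sum_{i\in F}x_i\not\equiv0\pmod m$. The indicator vector of $F$ violates this constraint and no other, so none of the constraints can be dropped. ∎

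## 6 Conclusion

We have shown that linear constraints modulo any fixed integer can be reduced to a subset of size $2^{n^{1/2+o(1)}}$ without changing the solutions. The underlying bound on the large spectrum also determines the exponent in approximate duality. Three questions remain open.

First, Corollary 14 does not say how to find the small subinstance efficiently. Greedy deletion finds it with a satisfiability oracle, but we know no polynomial-time method. The argument also gives nothing for constraints of degree at least two, whose coefficient vectors have dimension $\Omega(n^2)$.

Second, the maximum size of a matching vector family modulo 6 now lies between quasipolynomial and $2^{n^{1/2+o(1)}}$. By Proposition 17, approximate duality alone cannot lower the exponent $1/2$. Further progress will have to use more of the matching condition than the bias it implies.

Third, can the factor $n^\varepsilon$ in Theorem 12 be replaced by $\log n$? Vectors with independent sparse coordinates show that a logarithmic factor is necessary. Such an improvement would give approximate duality up to a factor $\sqrt{\log n}$ in the exponent.
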